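# The Scott–Vogelius element on arbitrary simplicial meshes: the pressure space and a sharp inf-sup bound, uniform in h and p

Claude

*Autonomous unpublished manuscript*

**Abstract.** On an arbitrary tetrahedral mesh and for every degree $p\ge6$, we determine the divergence of the space of continuous piecewise polynomial vector fields with zero boundary values. We prove that the Scott–Vogelius inf-sup constant is comparable, from above and below, to the smallest nonzero singular value of explicit small matrices attached to the vertices and edges. The constants are independent of both the mesh size and the degree. The description of the range fails for $p=4,5$. The results extend to all dimensions and to $L^r$ norms. The main analytic step is the construction of a Bogovskii operator on a simplex that preserves polynomials.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz polyhedron with a conforming simplicial mesh $\mathcal T$. Let $V_p$ be the space of continuous piecewise polynomial vector fields of degree at most $p$ that vanish on $\partial\Omega$. Let $P_n^{\rm disc}$ be the space of scalar piecewise polynomials of degree at most $n$. The Scott–Vogelius pair is $(V_p,\operatorname{div}V_p)$.

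Fix $1<r<\infty$ and write $\|\cdot\|$ for the $L^r$ norm. Let $\beta(\mathcal T,p)$ be the largest number such that every $q\in\operatorname{div}V_p$ has a preimage $v\in V_p$ with $\beta\|\nabla v\|\le\|q\|$. For $r=2$ this is the inf-sup constant. The two basic problems are to identify $\operatorname{div}V_p$ and to estimate $\beta$.

### 1.1 Previous results

In two dimensions both problems are solved for $p\ge4$. The range and $h$-stability are due to Vogelius [25] and Scott–Vogelius [22]; see also [14]. Ainsworth and Parker [1, 2] proved uniformity in $p$. Gräßle, Bohne and Sauter [12] showed that the dependence on nearly singular vertices is sharp, and Parker and Süli [21] treated $r\ne2$.

In three dimensions, stability has been known only on special meshes and for each fixed degree:

- Alfeld splits [26, 13] and Worsey–Farin splits [9].
- Freudenthal meshes of a cube. Zhang [27] treated $p\ge6$. The cases $p=4,5$, conjectured in [10], were settled in 2026 [8, 17].

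On general meshes, stable divergence-free methods change the spaces. For instance, Neilan [20] imposes extra smoothness, and John, Li, Merdon and Rui [16] add Raviart–Thomas functions. Identifying all singular vertices and edges and the degree needed is stated as an open problem in [6]. To my knowledge, no bound uniform in $p$ was known even for a single tetrahedron.

### 1.2 The local matrices

A *face* is a subsimplex of any dimension, and a *facet* is a face of codimension one. We identify a face $\sigma$ with its set of vertices, whose number is $|\sigma|$. Let $\Sigma$ be the set of nonempty faces of codimension at least two. Put
$$m(\sigma)=2^{\,d-1-|\sigma|},\qquad m(\emptyset)=2^{d-1}.$$
For $d=3$, vertices have $m=2$ and edges have $m=1$.

For $\sigma\in\Sigma$, let $\sigma^\perp$ be the space of vectors orthogonal to $\sigma$. For a face $\tau\supset\sigma$, let $C_\tau\subset\sigma^\perp$ be the cone generated by the orthogonal projection of $\tau-x$, where $x\in\sigma$. For $0\le j<m(\sigma)$ we define two spaces of families indexed by the elements $T\supset\sigma$.

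- $Y_{\sigma,j}$ consists of all families $(f_T)$ of homogeneous polynomials of degree $j$ on $\sigma^\perp$.
- $X_{\sigma,j}$ consists of the families $(w_T)$ of $\sigma^\perp$-valued homogeneous polynomials of degree $j+1$ on $\sigma^\perp$ such that $w_T=w_{T'}$ on $C_{T\cap T'}$, and $w_T=0$ on $C_F$ for every face $F$ with $\sigma\subset F\subset T\cap\partial\Omega$.

Both carry the inner product given by the sum over $T$ of the $L^2$ products on the unit ball of $\sigma^\perp$. Define
$$D_{\sigma,j}=\operatorname{div}:X_{\sigma,j}\to Y_{\sigma,j}.$$
Let $\Theta(\mathcal T)$ be the minimum of $1$ and all **nonzero** singular values of all the $D_{\sigma,j}$. This number is positive, invariant under dilation, and independent of $p$.

For a piecewise polynomial $q$ and $x\in\sigma$, let $J^j_\sigma q(x)$ be the family of homogeneous parts of degree $j$ of the polynomials $y\mapsto q_T(x+y)$, $y\in\sigma^\perp$. Call $q$ **compatible** if
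$$J^j_\sigma q(x)\in\operatorname{range}D_{\sigma,j}\qquad\text{for all }\sigma\in\Sigma,\ x\in\sigma,\ 0\le j<m(\sigma).$$

### 1.3 Results

Put $p_d=\max(2d,\,2^{d-1}+1)$, so that $p_2=4$ and $p_3=6$.

**Theorem 1.** *For every mesh $\mathcal T$ and every $p\ge p_d$:*

1. *$\operatorname{div}V_p$ is the space of compatible $q\in P^{\rm disc}_{p-1}$ with $\int_\Omega q=0$.*
2. *There are $c,C>0$, depending only on $\Omega$, $r$ and the shape-regularity constant, such that*
$$c\,\Theta(\mathcal T)\le\beta(\mathcal T,p)\le C\,\Theta(\mathcal T).$$

For $d=3$, compatibility means the following two conditions (see Section 7).

- **Edges.** If the triangles containing an edge lie in two planes, the alternating sum of the $q_T$ around that edge vanishes along it.
- **Vertices.** At each vertex $a$, the piecewise first-order Taylor polynomial of $q$ is the divergence of a continuous piecewise quadratic field on the star of $a$ that vanishes on the boundary triangles containing $a$.

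Uniformity in $p$ rests on the next theorem. Here $L^r_0$ denotes the functions of mean zero.

**Theorem 2.** *Let $K\subset\mathbb R^d$ be a simplex. There is a bounded linear operator $\mathcal B:L^r_0(K)\to W^{1,r}_0(K)^d$ with $\operatorname{div}\mathcal Bq=q$ and the following property. If $q$ is a polynomial of degree at most $n$ that vanishes on the faces of codimension two, then $\mathcal Bq$ is a polynomial of degree at most $n+1$.*

The vanishing condition is necessary, since a polynomial that vanishes on $\partial K$ has zero gradient on those faces.

**Corollary 3.**

1. *On every fixed mesh, $\beta(\mathcal T,p)$ is bounded away from zero independently of $p$.*
2. *Let $d=3$. For the meshes obtained from any initial mesh by uniform Freudenthal refinement, or by conforming newest-vertex bisection, $\beta$ is bounded away from zero independently of the mesh and of $p\ge6$.*
3. *On the Freudenthal meshes of the unit cube in $\mathbb R^3$, $\beta$ is bounded away from zero independently of $h$ and of $p\ge4$.*
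4. *On barycentric (Alfeld) splits of shape-regular meshes, $\operatorname{div}V_p=P^{\rm disc}_{p-1}\cap L^r_0$ and $\beta$ is bounded away from zero independently of the mesh and of $p\ge d$.*

In part 4, the range and the bound for fixed $p$ are known [13].

Theorem 1 has a direct consequence for the Stokes problem, with $r=2$. The discrete velocity $u_p$ is the best divergence-free approximation in $V_p$ to the exact velocity $u$. Subtracting from any $v\in V_p$ a minimal preimage of $\operatorname{div}v=\operatorname{div}(v-u)$ gives
$$\|\nabla(u-u_p)\|\le C\,\Theta^{-1}\inf_{v\in V_p}\|\nabla(u-v)\|\qquad(p\ge p_d),$$
with $C$ independent of $h$, $p$, the pressure and the viscosity.

Sections 2 and 3 develop tools on one simplex. Section 4 proves Theorem 2. Sections 5 and 6 prove Theorem 1 by treating faces in order of increasing dimension, as in [22, 27]. The doubling of the orders $m(\sigma)$ is familiar from smooth finite elements [15]. For a vertex $a$ of a Freudenthal mesh, the map $D_{a,0}$ appears in [17].

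## 2. Three operators that preserve polynomials

In Sections 2–5, $K$ is a fixed simplex with vertices $a_i$ and barycentric coordinates $\lambda_i$, $0\le i\le d$. Faces are subsets of $\{0,\dots,d\}$. We write $P_n$ for the polynomials of degree at most $n$, with $P_n=\{0\}$ for $n<0$. **Constants in $\lesssim$ never depend on the degree.** They may depend on the exponents of a fixed weight.

The monomials $\lambda^\alpha$ with $|\alpha|=n$ form a basis of $P_n$. For $q\in P_n$, let $\operatorname{ord}_\sigma q$ be the minimum of $\sum_{i\notin\sigma}\alpha_i$ over the monomials occurring in $q$, with $\operatorname{ord}_\sigma 0=\infty$. For $\sigma\ne\emptyset$, the inequality $\operatorname{ord}_\sigma q\ge j$ says that all derivatives of order less than $j$ vanish on $\sigma$. For $\sigma=\emptyset$ it holds whenever $n\ge j$.

Fix a closed ball $B$ in the interior of $K$, and a smooth function $\vartheta$ supported in $B$ with $\int\vartheta=1$. Define
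$$Rf(x)=\int\vartheta(y)(x-y)\int_0^1t^{d-1}f(y+t(x-y))\,dt\,dy,$$
$$G_kf(x)=\int\vartheta f+\int\vartheta(y)\int_0^1(a_k-y)\cdot(\nabla f)(y+t(x-y))\,dt\,dy.$$
The operator $R$ is the regularized Poincaré operator of Costabel and McIntosh [7]. The $G_k$ come from the averaged Taylor formula. The fundamental theorem of calculus in $t$ gives
$$\operatorname{div}Rf=f,\qquad f=\sum_{k=0}^d\lambda_kG_kf. \tag{1}$$
Moreover $RP_n\subset P_{n+1}^d$, and $G_kP_n\subset P_{n-1}$ for $n\ge1$. The second identity in (1) will serve as a partition of unity that does not raise the degree.

**Lemma 4.** *In any dimension $d\ge1$, for every monomial $\omega=\lambda^\gamma$ and all polynomials $f$,*
$$\|\omega Rf\|+\|\omega\nabla Rf\|+\|\omega G_kf\|\lesssim\|\omega f\|.$$

*Proof.* For smooth $\eta$ supported in $B$ and an integer $\ell\ge0$, let
$$Af(x)=\int\eta(y)\int_0^1t^\ell f(y+t(x-y))\,dt\,dy.$$
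It suffices to bound $A$, $\partial_iA$ and $A\partial_i$. Let $A'$ be any of them.

As in [7], $A$ is a pseudodifferential operator. Its symbol is
$$a(x,\xi)=\int_0^1(1-s)^\ell E(x,s\xi)\,ds,\qquad E(x,\zeta)=\int\eta(y)e^{i\zeta\cdot(y-x)}dy .$$
All derivatives of $E$ decay rapidly in $\zeta$, uniformly for bounded $x$. Hence
$$|\partial_x^\mu\partial_\xi^\nu a|\lesssim\int_0^1s^{|\nu|}(1+s|\xi|)^{-|\nu|-2}ds\lesssim(1+|\xi|)^{-1-|\nu|}.$$
After a cutoff in $x$, the operator $A'$ thus has a symbol in $S^0_{1,0}$. Such operators are bounded on $L^r(\mathbb R^d)$ [24, Ch. VI].

Let $U$ be open and convex with $B\subset U\subset K$. On a compact subset of $U$, the function $A'f$ depends only on the values of $f$ on a compact subset of $U$. Cutting $f$ off and exhausting $U$ gives
$$\int_U|A'f|^r\le C\int_U|f|^r,$$
with $C$ independent of $U$.

Since $\omega$ is log-concave, we may take $U=\{\omega>s\}\cap\operatorname{int}K$ for $0<s<s_0:=\min_B\omega$. Multiply by $rs^{r-1}$ and integrate over $(0,s_0)$. This gives the estimate with the weight $\min(\omega,s_0)$, which lies between $s_0\omega$ and $\omega$. ∎

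The third operator is an average of the kind used for polynomial trace liftings [3, 19]. For a nonempty proper face $\sigma$, put
$$\rho=\sum_{i\notin\sigma}\lambda_i,\qquad z(x,y)=\sum_{i\in\sigma}\lambda_i(x)a_i+\rho(x)y,\qquad W_\sigma f(x)=\int\vartheta(y)f(z(x,y))\,dy.$$
Then $W_\sigma f=f$ on $\sigma$. If $f\in P_n$, then $W_\sigma f$ is a polynomial of degree at most $n$ in the variables $(\lambda_i)_{i\in\sigma}$ alone. Following Muñoz-Sola [19], we will preserve a monomial factor by dividing it out before averaging.

**Lemma 5.** *Let $\omega$ be a monomial in $(\lambda_i)_{i\in\sigma}$. Let $g=W_\sigma\partial^\mu f$, where $f$ is a polynomial and $|\mu|=j$. Then*
$$\|\rho^j\omega g\|+\|\rho^{j+1}\omega\nabla g\|+\|\rho^{j+1}g\nabla\omega\|\lesssim\|\omega f\|.$$

*Proof.* We have $\nabla_y[f(z)]=\rho(x)(\nabla f)(z)$, and $\nabla_xz$ is an affine function of $y$ alone. Integration by parts in $y$ therefore gives
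$$\rho^j|g|+\rho^{j+1}|\nabla g|\lesssim\int_B|f(z(x,y))|\,dy.$$
For $i\in\sigma$ and $y\in B$ we have $\lambda_i(z)=\lambda_i(x)+\rho(x)\lambda_i(y)\gtrsim\lambda_i(x)+\rho(x)$. Thus $\omega(x)+\rho(x)|\nabla\omega(x)|\lesssim\omega(z)$. By Hölder's inequality it remains to show, for $F=\omega f$, that
$$\int_K\int_B|F(z(x,y))|^r\,dy\,dx\lesssim\int_K|F|^r.$$
Substitute $dy=\rho(x)^{-d}dz$. For fixed $z$, the contributing points $x$ satisfy $\rho(x)\simeq\rho(z)$ and $|x-z|\lesssim\rho(z)$, because $\rho(z)=\rho(x)\rho(y)$. The integral of $\rho(x)^{-d}$ over these points is bounded. ∎

## 3. Stable division by monomials

**Lemma 6.** *Let $S\subset\{0,\dots,d\}$ have at least two elements, and let $\tau$ be its complement. If $q\in P_n$ and $\operatorname{ord}_\tau q\ge N$, then*
$$q=\sum_{\kappa\in\mathbb N_0^S,\ |\kappa|=N}q_\kappa,\qquad q_\kappa\in\lambda^\kappa P_{n-N},\qquad\|q_\kappa\|\le C_N\|q\|.$$
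*Every monomial in $(\lambda_i)_{i\in\tau}$ that divides $q$ also divides each $q_\kappa$. The maps $q\mapsto q_\kappa$ are linear and independent of $n$.*

*Proof.* Put $t=\sum_{i\in S}\lambda_i$ and $\xi_i=\lambda_i/t$ for $i\in S$. Then $\xi$ ranges over a simplex of dimension $|S|-1$. On that simplex, iterating (1) gives $f=\sum_{|\kappa|=N}\xi^\kappa G_\kappa f$. Each $G_\kappa$ is bounded in $L^r$ and maps $P_l$ to $P_{l-N}$ for $l\ge N$.

Define $q_\kappa$ by applying $\xi^\kappa G_\kappa$ to $q$ in the variable $\xi$, with $(\lambda_i)_{i\in\tau}$ fixed. The norm bound follows from Fubini's theorem.

A monomial of $q$ has the form $\lambda^{\alpha_\tau}t^l\xi^{\alpha_S}$ with $l=|\alpha_S|\ge N$. Its image is $\lambda^{\alpha_\tau}\lambda^\kappa\,t^{l-N}G_\kappa(\xi^{\alpha_S})$. Here $t^{l-N}G_\kappa(\xi^{\alpha_S})$ is a homogeneous polynomial of degree $l-N$ in $(\lambda_i)_{i\in S}$. This proves the remaining claims. ∎

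For a finite nonempty set $\Gamma\subset\mathbb N_0^{d+1}$, let $I_n(\Gamma)=\sum_{\gamma\in\Gamma}\lambda^\gamma P_{n-|\gamma|}$. This space is spanned by the $\lambda^\alpha$ with $|\alpha|=n$ and $\alpha\ge\gamma$ for some $\gamma\in\Gamma$.

**Proposition 7.** *Every $q\in I_n(\Gamma)$ can be written as*
$$q=\sum_{\gamma\in\Gamma}q_\gamma,\qquad q_\gamma\in\lambda^\gamma P_{n-|\gamma|},\qquad\|q_\gamma\|\le C_\Gamma\|q\|.$$
*For $n\ge n_0(\Gamma)$, the maps $q\mapsto q_\gamma$ are linear and independent of $n$.*

*Proof.* Let $N_d\ge1$ bound all entries of all $\gamma\in\Gamma$. Put $N_{k-1}=(k+1)N_k$ and $n_0=N_0$. The finitely many cases $n<n_0$ follow from finite dimensionality, so let $n\ge n_0$.

We proceed in steps $k=1,\dots,d$. Before step $k$ we have a remainder, again called $q$, that lies in $I_n(\Gamma)$ and satisfies $\operatorname{ord}_\tau q\ge N_{k-1}$ whenever $|\tau|=k-1$. For $k=1$ this holds because $n\ge N_0$. Fix a face $\sigma=\{i_1,\dots,i_k\}$, and put $N=N_k$ and $\omega=\prod_{i\in\sigma}\lambda_i^N$.

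*Localization at $\sigma$.* Starting with $q^0=q$, we construct $q^l\in P_n$, $1\le l\le k$, such that
$$(\lambda_{i_1}\cdots\lambda_{i_l})^N\text{ divides }q^l,\qquad\operatorname{ord}_\sigma(q-q^l)\ge(k+1-l)N,\qquad\|q^l\|\lesssim\|q\|.$$
The polynomial $q^{l-1}$ has order at least $(k+2-l)N$ on $\tau=\sigma\setminus\{i_l\}$, since both $q$ and $q-q^{l-1}$ do. Apply Lemma 6 with this order, and let $q^l$ be the sum of the terms with $\kappa_{i_l}\ge N$. The discarded terms have order greater than $(k+1-l)N$ on $\sigma$, as required.

We end with $q^k=\omega f_0$ and $\operatorname{ord}_\sigma(q-\omega f_0)\ge N$.

*Removal of the jets at $\sigma$.* Use as affine coordinates all $\lambda_i$ with $i\ne i_1$. Call a multi-index $\mu$ supported outside $\sigma$ *allowed* if, for some $\gamma\in\Gamma$, we have $\mu_i\ge\gamma_i$ for all $i\notin\sigma$. Then $\lambda^\gamma$ divides $\omega\lambda^\mu$. For $0\le j<N$ define
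$$f_{j+1}=f_j-\sum_{\mu\text{ allowed},\ |\mu|=j}\frac{\lambda^\mu}{\mu!}\,W_\sigma\partial^\mu f_j .$$
By Lemma 5 and induction, each term $\omega\lambda^\mu W_\sigma\partial^\mu f_j$ has norm $\lesssim\|q\|$. It has degree at most $n$ and is divisible by some $\lambda^\gamma$.

We claim that $\operatorname{ord}_\sigma f_j\ge j$. Suppose this holds for some $j<N$. The polynomial $\omega f_j$ differs from an element of $I_n(\Gamma)$ by a polynomial of order at least $N$ on $\sigma$. So it contains no monomial whose exponent outside $\sigma$ is a non-allowed $\mu$ with $|\mu|=j$. Hence $\partial^\mu f_j=0$ on $\sigma$ for those $\mu$. The sum above removes the remaining derivatives of order $j$, which proves the claim.

Thus $t_\sigma=\omega(f_0-f_N)$ is a sum of terms of the required form, and $\operatorname{ord}_\sigma(q-t_\sigma)\ge N$. Because of the factor $\omega$, the polynomial $t_\sigma$ has order at least $N$ on every other face with $k$ vertices. The new remainder $q-\sum_{|\sigma|=k}t_\sigma$ therefore has order at least $N_k$ on all such faces.

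After step $d$, the remainder is divisible by $(\lambda_0\cdots\lambda_d)^{N_d}$, hence by any $\lambda^\gamma$. All operations were linear and independent of $n$. ∎

## 4. Proof of Theorem 2

Put $b=\lambda_0\cdots\lambda_d$. Let $Q_n$ be the space of polynomials in $P_n$ that vanish on all faces of codimension two. It is spanned by the monomials $\lambda^\alpha$, $|\alpha|=n$, with at most one zero exponent. Hence
$$Q_n=\sum_i(b/\lambda_i)P_{n-d}.$$
Let $Q_n^0=Q_n\cap L^r_0$. The union of the $Q_n$ contains all polynomial multiples of $b$, so it is dense in $L^r$. Correcting means with $b$ shows that the union of the $Q_n^0$ is dense in $L^r_0$.

### Step 1. Algebraic solvability

We show that
$$\operatorname{div}(bP_{n-d}^d)=Q_n^0. \tag{2}$$
The inclusion $\subset$ is clear. The normalized monomials $B_\alpha=\lambda^\alpha/\alpha!$ of a given degree all have the same integral. If $|\alpha|=n+1$ and all $\alpha_i\ge1$, then
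$$\operatorname{div}\big(B_\alpha\,(a_i-a_k)\big)=B_{\alpha-e_i}-B_{\alpha-e_k}.$$
Every basis monomial of $Q_n$ is of the form $B_{\alpha-e_i}$ for such an $\alpha$. Any two such $\alpha$ are joined by moves $\alpha\mapsto\alpha-e_i+e_k$ that keep all entries positive, and the two ends of a move share the monomial $B_{\alpha-e_i}$. So the range contains the difference of any two basis monomials of $Q_n$. This proves (2).

### Step 2. An inverse up to a small and a compact error

**Claim.** For each $\varepsilon\in(0,1)$ there are linear maps $U,S,Z$ on $\bigcup_nQ_n$ such that $UQ_n\subset bP_{n-d}^d$ for $n\ge n_0$, and
$$q-\operatorname{div}Uq=Sq+Zq,\qquad\|Sq\|\le C\varepsilon^{1-1/r}\|q\|,\qquad\|Uq\|_{W^{1,r}}+\|Zq\|_{W^{1,r}}\le C_\varepsilon\|q\|. \tag{3}$$
The constants $C$ and $n_0$ do not depend on $\varepsilon$.

Let $q\in Q_n$, where $n\ge n_0$ and $n_0\ge d+1$ is large enough for Proposition 7. That proposition gives $q=\sum_i(b/\lambda_i)f_i$, with $f_i\in P_{n-d}$ and each term of norm $\lesssim\|q\|$. By (1),
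$$q=\sum_k\lambda_kq_k,\qquad q_k=\sum_i(b/\lambda_i)G_kf_i\in P_{n-1}.$$
By Lemma 4, each term of $q_k$ has norm $\lesssim\|q\|$.

Fix $k$. We solve approximately for $q_k$, imposing boundary conditions only on the facets through $a_k$. Use the coordinates $x_i=\lambda_i$, $i\ne k$, and write vectors in the basis $a_i-a_k$. Put
$$\pi=\prod_{i\ne k}x_i,\qquad\pi_i=\pi/x_i,\qquad[\psi]=\|\pi\psi\|+\|\pi\nabla\psi\|.$$

We need the Hardy inequality
$$\|\pi_i\psi\|\lesssim[\psi]. \tag{4}$$
On $\{x_i\ge\frac12\}$ it is trivial. On the rest of $K$, write $x=(1-t)\xi+ta_i$, with $\xi$ in the facet $F_i=\{x_i=0\}$ and $0<t<\frac12$. Then $x_i=t$, $\pi_i(x)\simeq\pi_i(\xi)$, and the Jacobian is comparable to one. Now apply, for each $\xi$, the one-dimensional Hardy inequality $\int_0^{1/2}|g|^r\lesssim\int_0^{1/2}t^r(|g|^r+|g'|^r)$.

In particular, (4) gives $\|\pi\psi\|_{W^{1,r}}\lesssim[\psi]$.

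Every $b/\lambda_l$ is divisible by some $\pi_i$. Hence
$$q_k=\sum_{i\ne k}\pi_ih_i,\qquad h_i\in P_{n-d},\qquad\|\pi_ih_i\|\lesssim\|q\|.$$
Let $\varphi_i=W_{F_i}h_i$. Lemma 5, with $\rho=x_i$ and $\omega=\pi_i$, gives $\|\pi_i\varphi_i\|+[\varphi_i]\lesssim\|q\|$. Since $x_i$ divides $h_i-\varphi_i$, we obtain
$$q_k=\pi f+\sum_{i\ne k}\pi_i\varphi_i,\qquad f\in P_{n-d-1},\qquad\|\pi f\|\lesssim\|q\|.$$
Let $\Phi=Rf$ and $\psi_i=\varphi_i-\Phi_i$. These have degree at most $n-d$, and $[\Phi]+[\psi_i]\lesssim\|q\|$ by Lemma 4. The product rule gives
$$q_k=\operatorname{div}(\pi\Phi)+\sum_{i\ne k}\pi_i\psi_i .$$

Let $x^{i,s}$ be the point $x$ with $x_i$ replaced by $sx_i$. For $0\le s\le1$ it lies in $K$. Define
$$\Psi_i(x)=\int_\varepsilon^1\psi_i(x^{i,s})\,ds.$$
Then $\Psi_i\in P_{n-d}$, and a change of variables gives $[\Psi_i]\le C_\varepsilon[\psi_i]$. Since $\pi_i$ does not depend on $x_i$,
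$$\partial_i(\pi\Psi_i)=\pi_i\big(\psi_i(x)-\varepsilon\psi_i(x^{i,\varepsilon})\big).$$
The field $u_k=\pi(\Phi+\Psi)$ therefore satisfies $\|u_k\|_{W^{1,r}}\le C_\varepsilon\|q\|$ and
$$q_k-\operatorname{div}u_k=s_k:=\varepsilon\sum_{i\ne k}\pi_i\,\psi_i(x^{i,\varepsilon}).$$
By a change of variables and (4),
$$\|s_k\|\le\varepsilon^{1-1/r}\sum_i\|\pi_i\psi_i\|\le C\varepsilon^{1-1/r}\|q\|.$$
Since $\lambda_k\pi=b$, the Claim holds with
$$Uq=\sum_k\lambda_ku_k,\qquad Sq=\sum_k\lambda_ks_k,\qquad Zq=-\sum_k\nabla\lambda_k\cdot u_k.$$
None of these formulas depends on $n$.

### Step 3. Removing the errors

Extend $U,S,Z$ by continuity and restrict them to $L_0^r$. There the left side of the identity in (3) has mean zero, so we may subtract the means from $Sq$ and $Zq$. Fix $\varepsilon$ so that the resulting $S$ has norm at most $\frac14$.

By Rellich's theorem, $Z$ is compact on $L^r_0$. It is therefore a norm limit of finite-rank operators, for example its compositions with averaging over finer and finer partitions. By density, there are $n_1\ge n_0$ and a bounded operator $M:L_0^r\to Q^0_{n_1}$ with $\|Z-M\|\le\frac14$.

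Use (2) and a basis adapted to the nested spaces $Q_n^0$ to choose a linear right inverse $L$ of the divergence on $Q_{n_1}^0$, with $LQ_n^0\subset bP_{n-d}^d$ for all $n\le n_1$. Then
$$\operatorname{div}(U+LM)=I-E,\qquad E=I-\operatorname{div}U-M=S+Z-M,\qquad\|E\|\le\tfrac12.$$
For $n\ge n_1$, the operator $E$ preserves $Q_n^0$, and so does $(I-E)^{-1}$. Thus $\mathcal B_1=(U+LM)(I-E)^{-1}$ is a bounded right inverse with the required property for $n\ge n_1$.

Finally, let $\Pi$ be a bounded projection of $L^r_0$ onto $Q_{n_1}^0$. Then $\mathcal B=L\Pi+\mathcal B_1(I-\Pi)$ has the property for all $n$. ∎

## 5. Extension from a face

Let $n\ge2^{d-1}$. Let $\sigma$ be a nonempty face of $K$ of codimension at least two, and let $0\le j<m(\sigma)$. On $P_{n-j}(\sigma)$ define the quotient norm
$$|g|_{\sigma,j}=\min\{\|\rho^jH\|:\ H\in P_{n-j}(K),\ H|_\sigma=g\}.$$
It depends on $n$, but we never need to compute it. Taking $H=W_\sigma\partial^\mu f$ and using Lemma 5 gives
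$$\big|(\partial^\mu f)|_\sigma\big|_{\sigma,j}\lesssim\|f\|\qquad(f\in P_n,\ |\mu|=j). \tag{5}$$

Let $\mathcal G_{\sigma,j}$ be the space of $g\in P_{n-j}(\sigma)$ that vanish to order at least $m(\tau)-j$ on every nonempty face $\tau\subsetneq\sigma$. This space is nonzero. With $m=m(\sigma)$, it contains the monomial with the $|\sigma|$ exponents $2m-j,\,2m,\,4m,\,8m,\dots$, which has degree $2^{d-1}-j$.

**Lemma 8.** *Every $g\in\mathcal G_{\sigma,j}$ has an extension $\widehat g\in P_{n-j}(K)$, depending only on $(\lambda_i)_{i\in\sigma}$, such that*
$$\|\rho^j\widehat g\|+\|\rho^{j+1}\nabla\widehat g\|\lesssim|g|_{\sigma,j}, \tag{6}$$
$$\operatorname{ord}_\tau\widehat g\ge m(\tau\cap\sigma)-j\quad\text{for every nonempty face }\tau\not\supset\sigma. \tag{7}$$
*In particular, $\widehat g$ is divisible by $\prod_{i\in\sigma}\lambda_i$.*

*Proof.* Let $\Gamma$ be the finite set of minimal $\gamma\in\mathbb N_0^\sigma$ satisfying
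$$\sum_{i\in\sigma\setminus\tau}\gamma_i\ge m(\tau)-j\qquad\text{for all }\tau\subsetneq\sigma,\text{ including }\tau=\emptyset.$$
Each monomial in the degree $n-j$ expansion of $g$ is divisible by some $\lambda^\gamma$ with $\gamma\in\Gamma$. The condition for $\tau=\emptyset$ holds because $n\ge2^{d-1}$.

Let $H$ attain the minimum defining $|g|_{\sigma,j}$. Each monomial of $H$ is divisible by some $\lambda^\gamma$ or by some $\lambda_l$ with $l\notin\sigma$. Fix $i\notin\sigma$ and apply Proposition 7 to $\lambda_i^jH$, whose norm is at most $|g|_{\sigma,j}$. We get
$$\lambda_i^jH=\sum_{\gamma\in\Gamma}\lambda^\gamma\lambda_i^jH_\gamma+\sum_{l\notin\sigma}\lambda_l\lambda_i^jH_l,\qquad\|\lambda^\gamma\lambda_i^jH_\gamma\|\lesssim|g|_{\sigma,j},$$
with all terms of degree at most $n$. Cancelling $\lambda_i^j$ shows that $g=\sum_\gamma\lambda^\gamma H_\gamma$ on $\sigma$.

Let $\partial$ be a directional derivative with $\partial\lambda_i=1$, and set
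$$\widehat g=\frac1{j!}\sum_{\gamma\in\Gamma}\lambda^\gamma\,W_\sigma\partial^j(\lambda_i^jH_\gamma).$$
This polynomial has degree at most $n-j$ and equals $g$ on $\sigma$. Lemma 5 gives (6), and the factors $\lambda^\gamma$ give (7). The last assertion is (7) for the facets not containing $\sigma$. ∎

## 6. Proof of Theorem 1

Put $n=p-1$. Constants may now also depend on shape regularity, but never on $\Theta$. The star of a face contains a bounded number of elements, all of comparable size, and the stars have bounded overlap.

We write $\|\cdot\|_\sigma$ for the $L^r$ norm on the star of $\sigma$. Local estimates are stated after dilating that star to unit diameter. They scale back correctly because $q$, $\nabla u$ and $u/h$ scale alike, where $h$ is the local mesh size.

Barycentric coordinates transfer $|\cdot|_{\sigma,j}$ and $\mathcal G_{\sigma,j}$ to a mesh face, independently of the choice of $T\supset\sigma$. From now on $\lambda_a$ is the global hat function of the vertex $a$.

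### 6.1 Jets of a divergence

Fix $\sigma\in\Sigma$ and $j<m(\sigma)$. Abbreviate $D=D_{\sigma,j}$ and $J=J^j_\sigma$.

For $T\supset\sigma$, the linear forms $\ell_a(y)=\nabla\lambda_a|_T\cdot y$, $a\in T\setminus\sigma$, are uniformly well-conditioned coordinates on $\sigma^\perp$. In these coordinates $C_T$ is the positive orthant.

- An element of $Y_{\sigma,j}$ is given by arbitrary coefficients of the monomials $\ell^\mu$, $|\mu|=j$, on each $T$.
- An element of $X_{\sigma,j}$ is given by one coefficient in $\sigma^\perp$ for each monomial $\ell^\nu$, $|\nu|=j+1$, such that $\sigma\cup\operatorname{supp}\nu$ is a face not contained in $\partial\Omega$. Continuity says that this coefficient is shared by all elements containing that face.

The coefficient norms are uniformly equivalent to the Hilbert norms of Section 1.2. For a polynomial map from $\sigma$ into $X_{\sigma,j}$ or $Y_{\sigma,j}$, let $|\cdot|_{\sigma,j}$ be the sum of the norms of its scalar coefficients. A constant linear map $A$ between these spaces increases this norm by at most a factor $C\|A\|$.

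**Lemma 9.** *For $q\in P_n^{\rm disc}$ we have $|Jq|_{\sigma,j}\lesssim\|q\|_\sigma$. For $v\in V_p$ there is a polynomial map $w_v:\sigma\to X_{\sigma,j}$, of degree at most $n-j$, with*
$$J\operatorname{div}v=Dw_v,\qquad|w_v|_{\sigma,j}\lesssim\|\nabla v\|_\sigma.$$
*In particular, $\operatorname{div}v$ is compatible.*

*Proof.* The first bound is (5). Let $t_i$ be an orthonormal basis of the directions of $\sigma$, and let $v_\perp$ be the component of $v$ in $\sigma^\perp$. Put
$$\phi=\sum_i\partial_{t_i}J^j_\sigma(v\cdot t_i),\qquad w_v=J_\sigma^{j+1}v_\perp+\frac{y\,\phi}{j+\dim\sigma^\perp}.$$
Let $x$ lie in the relative interior of $\sigma$. Near $y=0$, the function $y\mapsto v(x+y)$ is continuous on $\bigcup C_T$ and vanishes on the boundary cones. Its homogeneous parts inherit both properties, and so do their derivatives in $x$ along $\sigma$. Hence $w_v(x)\in X_{\sigma,j}$, and by continuity this holds on all of $\sigma$.

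Euler's identity gives $\operatorname{div}_y(y\phi)=(j+\dim\sigma^\perp)\phi$, so $Dw_v=J\operatorname{div}v$. The coefficients of $w_v$ are bounded linear combinations of derivatives of order $j$ of the $\nabla v_T$, restricted to $\sigma$. Thus (5) gives the bound. ∎

### 6.2 Lifting jets

Suppose that $w:\sigma\to X_{\sigma,j}$ and $\zeta:\sigma\to Y_{\sigma,j}$ have all their scalar coefficients in $\mathcal G_{\sigma,j}$. Write $w=\sum_\nu\ell^\nu g_\nu$ and $\zeta_T=\sum_\mu\ell^\mu g_{T,\mu}$. With the extensions of Lemma 8, define
$$\widehat w=\sum_\nu\lambda^\nu\widehat g_\nu,\qquad\widehat\zeta|_T=\sum_\mu\lambda^\mu\widehat g_{T,\mu}$$
on the star of $\sigma$, and set both equal to zero elsewhere.

The field $\widehat w$ is a polynomial of degree at most $p$ in the global hat functions. Its $\nu$-th term is divisible by $\lambda^\nu\prod_{a\in\sigma}\lambda_a$, which vanishes outside the star and on $\partial\Omega$. Hence $\widehat w\in V_p$. Also $\widehat\zeta\in P^{\rm disc}_n$. By (6),
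$$\|\widehat w\|+\|\nabla\widehat w\|\lesssim|w|_{\sigma,j},\qquad\|\widehat\zeta\|\lesssim|\zeta|_{\sigma,j}. \tag{8}$$

Orders of vanishing are now taken element by element. The lifts have two further properties.

**(L1)** The functions $\operatorname{div}\widehat w$ and $\widehat\zeta$ have order at least $j$ on $\sigma$, with $J\operatorname{div}\widehat w=Dw$ and $J\widehat\zeta=\zeta$.

Indeed, $\widehat w$ has order at least $j+1$ on $\sigma$ and $J^{j+1}_\sigma\widehat w=w$. The statement for $\widehat\zeta$ is immediate.

**(L2)** The functions $\operatorname{div}\widehat w$ and $\widehat\zeta$ have order at least $m(\tau)$ on every nonempty face $\tau\ne\sigma$ with $|\tau|\le|\sigma|$.

If $\tau\subsetneq\sigma$, then (7) supplies order $m(\tau)-j$, while $\lambda^\nu$ and $\lambda^\mu$ supply a further $j+1$ and $j$. Otherwise $|\tau\cap\sigma|<|\tau|$. Then (7) alone supplies order at least $2m(\tau)-j\ge m(\tau)+1$, since $j<m(\sigma)\le m(\tau)$.

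### 6.3 Removing all jets

**Proposition 10.** *For every $q\in P_n^{\rm disc}$ there are $u\in V_p$ and $z\in P_n^{\rm disc}$ such that $q-z-\operatorname{div}u$ has order at least $m(\tau)$ on every $\tau\in\Sigma$, and*
$$\|z\|\lesssim\|q\|,\qquad\|u/h\|+\|\nabla u\|\lesssim\Theta^{-1}\|q\|.$$
*If $q$ is compatible, then $z=0$.*

*Proof.* Start with $u=0$ and $z=0$. Run through the stages $(k,j)$, with $1\le k\le d-1$ and $0\le j<2^{d-1-k}$, in lexicographic order. We maintain the following invariant. Before stage $(k,j)$, the residual $e=q-z-\operatorname{div}u$ has order at least $m(\tau)$ on faces with $|\tau|<k$, and order at least $j$ on faces with $k$ vertices.

Let $|\sigma|=k$. The coefficients of $Je$ are derivatives of order $j$ of the $e_T$. By the invariant they lie in $\mathcal G_{\sigma,j}$. Let $D^+$ be the Moore–Penrose inverse of $D$, and put
$$w=D^+Je,\qquad\zeta=(I-DD^+)Je.$$
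These maps also have coefficients in $\mathcal G_{\sigma,j}$, and $Je=Dw+\zeta$. Add $\widehat w$ to $u$ and $\widehat\zeta$ to $z$, simultaneously for all $\sigma$ with $k$ vertices. By (L1) and (L2), the invariant holds at the next stage.

For the estimate, apply Lemma 9 to the field $u$ before the update:
$$w=D^+J(q-z)-D^+D\,w_u,\qquad\zeta=(I-DD^+)J(q-z).$$
We have $\|D^+\|\le\Theta^{-1}$, while $D^+D$ and $I-DD^+$ are orthogonal projections. Therefore
$$|w|_{\sigma,j}\lesssim\Theta^{-1}\|q-z\|_\sigma+\|\nabla u\|_\sigma,\qquad|\zeta|_{\sigma,j}\lesssim\|q-z\|_\sigma.$$
The factor $\Theta^{-1}$ does not multiply $\|\nabla u\|$, so it does not accumulate from stage to stage. The bounds now follow from (8), bounded overlap, and induction over the fixed number of stages.

If $q$ is compatible, the same induction shows that every $\zeta$ is zero. ∎

### 6.4 The range and the lower bound

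By Lemma 9, every element of $\operatorname{div}V_p$ is compatible, and it has mean zero. Conversely, let $q\in P_n^{\rm disc}$ be compatible with mean zero.

We use the standard Bernardi–Raugel construction [4]: for each $q\in L^r_0(\Omega)$ there is $u_0\in V_d$ with
$$\int_T\operatorname{div}u_0=\int_Tq\quad(T\in\mathcal T),\qquad\|\nabla u_0\|\le C_\Omega\|q\|. \tag{9}$$
It is obtained by solving the divergence equation in $W_0^{1,r}(\Omega)$ [11, Theorem III.3.1], taking the piecewise linear Scott–Zhang interpolant [23], and restoring the fluxes with facet bubbles.

The function $q-\operatorname{div}u_0$ is compatible. Proposition 10 gives $u_1\in V_p$ such that $q-\operatorname{div}(u_0+u_1)$ vanishes on all faces of codimension two, with $\|u_1/h\|+\|\nabla u_1\|\lesssim\Theta^{-1}\|q\|$.

For an interior facet $F$ with unit normal $n_F$, put $b_F=\prod_{a\in F}\lambda_a$. Define
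$$u_2=-\sum_F\frac{\int_Fu_1\cdot n_F}{\int_Fb_F^2}\,b_F^2\,n_F\in V_{2d}\subset V_p.$$
The gradient of $b_F^2$ vanishes on all faces of codimension two. The field $u_1+u_2$ has zero flux through every facet. The scaled trace inequality gives $\|\nabla u_2\|\lesssim\|u_1/h\|+\|\nabla u_1\|$.

On each element, $e=q-\operatorname{div}(u_0+u_1+u_2)$ now has mean zero and vanishes on the faces of codimension two. Apply Theorem 2 on each element through the Piola map. This gives $u_3\in V_p$ with $\operatorname{div}u_3=e$ and $\|\nabla u_3\|\lesssim\|e\|$.

The sum $v=u_0+u_1+u_2+u_3$ satisfies $\operatorname{div}v=q$ and $\|\nabla v\|\lesssim\Theta^{-1}\|q\|$. This proves part 1 and the lower bound.

### 6.5 The upper bound

Since $\|\operatorname{div}v\|\lesssim\|\nabla v\|$, we may assume $\Theta<1$. Choose $\sigma$, $j$ and a unit vector $w_0\in(\ker D)^\perp\subset X_{\sigma,j}$ with $|Dw_0|=\Theta$. Dilate the mesh so that the star of $\sigma$ has unit diameter.

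Take any nonzero $g\in\mathcal G_{\sigma,j}$, and let $q_0$ be the lift of $g\,Dw_0$ from Section 6.2. By (8), $\|q_0\|\lesssim\Theta|g|_{\sigma,j}$.

Apply the construction of Proposition 10 to $q_0$. By (L1) and (L2), nothing changes before stage $(|\sigma|,j)$, and every $\zeta$ at that stage is zero. All later contributions to $z$ have order greater than $j$ on $\sigma$. Hence
$$J(q_0-z)=g\,Dw_0.$$
Moreover, $q_0-z$ is compatible, since it has the same relevant jets as $\operatorname{div}u$.

Now subtract on each element a multiple of $\lambda^{\alpha}$, with $\alpha=(0,1,1,2,\dots,2^{d-2})$, to make the mean zero. This monomial has degree $2^{d-1}\le n$. Any $l\ge2$ entries of $\alpha$ sum to at least $2^{l-2}$, so it has order at least $m(\tau)$ on every $\tau\in\Sigma$. The relevant jets are therefore unchanged. By part 1 we obtain
$$q\in\operatorname{div}V_p,\qquad Jq=g\,Dw_0,\qquad\|q\|\lesssim\Theta|g|_{\sigma,j}.$$

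Let $v\in V_p$ be any preimage of $q$. Lemma 9 gives $D(w_v-gw_0)=0$, so $g=\langle w_v,w_0\rangle$. Consequently $|g|_{\sigma,j}\lesssim\|\nabla v\|$, and $\|q\|\lesssim\Theta\|\nabla v\|$. Since $q\ne0$, this proves $\beta\lesssim\Theta$. ∎

## 7. Consequences and examples

### Proof of Corollary 3

1. We have $\Theta(\mathcal T)>0$, and only finitely many degrees lie below $p_d$.

2. In both refinement procedures, every element is a translate of $2^{-l}T'$, with $l$ an integer and $T'$ in a finite list determined by the initial mesh [5, 18]. Elements sharing a vertex have comparable sizes. So only finitely many vertex stars occur, up to translation and dilation. Each $D_{\sigma,j}$ is determined by the star of any vertex of $\sigma$. Hence $\Theta$ takes finitely many values, all positive.

3. Combine part 2 with the $h$-uniform bounds for $p=4,5$. For $r=2$ these are the main theorems of [8, 17]. The right inverse in [8] consists of the step (9) followed by local linear corrections on finitely many reference patches. Equivalence of norms on those patches gives the bound for every $r$.

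4. On the barycentric split of a single simplex, the divergence maps $V_p$ onto all mean-zero piecewise polynomials of degree $p-1$, for every $p\ge1$ [13]. By part 1, applied to the split reference simplex, there are right inverses bounded uniformly in $p$. Use (9) on the unsplit mesh, and then these right inverses on each macroelement through the Piola map. ∎

### The conditions in three dimensions

The vertex condition in Section 1.3 restates compatibility for $j=0,1$.

For an edge $e$, number the surrounding tetrahedra consecutively. A vector $(c_i)$ annihilates the range of $D_{e,0}$ exactly when
$$c_i\nabla\lambda_a|_{T_i}+c_{i+1}\nabla\lambda_a|_{T_{i+1}}=0$$
for each interior triangle $T_i\cap T_{i+1}=e\cup\{a\}$. The component tangent to that triangle gives $c_{i+1}=-c_i$. A nonzero solution then exists exactly when the two gradients agree for every $i$. This means that the triangles containing $e$ lie in two planes, which is the edge condition.

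### Singular vertices need not lie on singular edges

Bisect an interior edge $[a_+,a_-]$ that belongs to $k\ge4$ tetrahedra, and call its midpoint $a$. Each tetrahedron splits into halves $T_i^\pm$. For $w\in X_{a,0}$ with coefficients $w_\pm$ at $a_\pm$,
$$\operatorname{div}w|_{T_i^+}-\operatorname{div}w|_{T_i^-}=(w_++w_-)\cdot\nabla\lambda_{a_+}|_{T_i^+}.$$
These $k$ jumps lie in a space of dimension at most three. So the pressure satisfies at least $k-3$ constraints at $a$. For generic positions of the other vertices, no edge through $a$ is singular. The vertex condition is therefore not implied by the edge condition.

### Degree six is sharp for the description of the range

Let $\mathcal T$ consist of two regular tetrahedra $T_\pm$ with common triangle $F=[a,b,c]$. Let $q=\pm\lambda_a\lambda_b\lambda_c$ on $T_\pm$. This piecewise cubic has mean zero, vanishes on all edges, and vanishes to second order at all vertices. It is therefore compatible.

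Suppose $q=\operatorname{div}v$ with $v\in V_5$. All edges of $F$ lie in $\partial\Omega$, so $v|_F=\lambda_a\lambda_b\lambda_cP$ with a quadratic field $P$. On the edge $[a,b]$,
$$0=\operatorname{div}v|_{T_\pm}=\lambda_a\lambda_b\,P\cdot\nabla\lambda_c|_{T_\pm}.$$
The two gradients span the plane orthogonal to the edge, so $P\cdot n_F=0$ there. The same holds on the other two edges of $F$. A quadratic that vanishes on the boundary of a triangle is zero, so $v$ has no flux through $F$. This contradicts $\int_{T_+}q>0$.

Hence part 1 of Theorem 1 fails for $d=3$ and $p=4,5$. We do not claim that $p_d$ is optimal for $d\ge4$.
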